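\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,bm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\JJ}{\mathcal J}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
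\newcommand{\bmu}{\bm\mu}
\newcommand{\bphi}{\bm\phi}
\newcommand{\bpsi}{\bm\psi}
\newcommand{\bze}{\bm\zeta}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\sc Long-time dynamics of the Cahn--Hilliard equation\\ for vanishing kinetic rate,\\ and gradient flows with one slow variable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cahn--Hilliard equation with analytic potentials and with dynamic boundary conditions of kinetic rate $1/L$. As $L\to\infty$, a second conservation law emerges and the \L ojasiewicz--Simon method degenerates. We prove that orbits of bounded energy nevertheless have bounded length, uniformly in $L\in[0,\infty]$. Without any nondegeneracy assumption, we deduce that whole orbits subconverge, as $L\to\infty$, to finite chains of orbits and curves of equilibria of the Liu--Wu model. The global attractors accumulate only on such chains, and on the time scale $t\sim L$ the bulk mass solves a scalar differential equation with finitely many switches.

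The proof rests on a general length estimate for gradient flows with one slow variable, which has two further consequences. The convergence theorems of \L ojasiewicz and Simon extend to energies that depend on time in a definable way, with no condition on the rate of decay. Moreover, Thom's gradient conjecture holds in every o-minimal structure.
\end{abstract}

\begin{small}
\noindent{\bf Keywords:} Cahn--Hilliard equation, dynamic boundary conditions, singular limit, global attractor, \L ojasiewicz--Simon inequality, o-minimal structure, gradient conjecture.\\[1ex]
\noindent{\bf MSC classification:} 35B25, 35B40, 35B41, 35K61, 37C60, 03C64.
\end{small}

\setlength\parindent{0ex}
\setlength\parskip{1ex}

\section{Introduction}

Phase separation of a binary mixture in a bounded container $\Omega\subset\R^d$ is commonly modeled by the Cahn--Hilliard equation \cite{CH}. If the mixture interacts with the wall $\Gamma=\partial\Omega$, its state consists of a phase field $u$ in $\Omega$ and its trace $v$ on $\Gamma$. In normalized units, the free energy is
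\begin{equation}\label{EN}
E(u,v)=\int_\Omega \tfrac12|\nabla u|^2+F(u)\dd x+\int_\Gamma \tfrac12|\nabla_\Gamma v|^2+G(v)\dd\Gamma ,
\end{equation}
where $F$ and $G$ are double-well potentials such as $\frac14(s^2-1)^2$. We are concerned with the following gradient flow of $E$:
\begin{subequations}\label{CH}
\begin{alignat}{3}
&\partial_t u=\Delta\mu, &\qquad&\mu=-\Delta u+F'(u) &\qquad&\text{in }\Omega\times(0,\infty),\\
&\partial_t v=\Delta_\Gamma\theta-\beta\partial_{\mathbf n}\mu, &&\theta=-\Delta_\Gamma v+G'(v)+\partial_{\mathbf n}u &&\text{on }\Gamma\times(0,\infty),\\
&u=v, &&L\,\partial_{\mathbf n}\mu=\beta\theta-\mu &&\text{on }\Gamma\times(0,\infty).\label{CH:3}
\end{alignat}
\end{subequations}
Here $\beta>0$ is fixed, and the \emph{kinetic rate} $1/L$ measures how fast material is adsorbed by the wall or released from it. The total mass $m=\beta\int_\Omega u\dd x+\int_\Gamma v\dd\Gamma$ is conserved for every $L\in[0,\infty]$.

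\paragraph{Positive kinetic rate (GMS and KLLM models).}
The case $L=0$ is due to Goldstein, Miranville and Schimperna \cite{GMS}, and the case $0<L<\infty$ to Knopf, Lam, Liu and Metzger \cite{KLLM}. These models share one set $\NN_m$ of equilibria: the states for which $\mu$ and $\theta$ are constant and $\mu=\beta\theta$. Garcke, Knopf and Yayla \cite{GKY} constructed the global attractors $\mathcal A^L_m$ and proved convergence to a single equilibrium for analytic potentials. They also showed that global and exponential attractors are stable as $L\to0$.

\paragraph{Zero kinetic rate (LW model).}
For $L=\infty$, the second condition in \eqref{CH:3} is read as $\partial_{\mathbf n}\mu=0$. This is the model of Liu and Wu \cite{LW}, in which the bulk mass $p=\int_\Omega u\dd x$ is conserved as well. Its set $\NN^\infty_m$ of equilibria is larger, because the constants $\mu$ and $\theta$ need no longer be related.

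\paragraph{The limit of vanishing kinetic rate.}
On bounded time intervals, solutions converge to solutions of the LW model as $L\to\infty$ \cite{KLLM}. The long-time dynamics in this limit was left open in \cite[Sect.~1 and Rem.~5.6]{GKY}, where the additional conservation law is identified as the obstacle. For large $L$, the bulk mass drifts with speed $O(1/L)$ and drags the solution along $\NN^\infty_m$. That set may contain continua and bifurcation points of any degeneracy. The square root of the dissipation controls the gradient of $E$ only up to a factor of order $\sqrt L$, so the length bound furnished by the \L ojasiewicz--Simon inequality blows up. It therefore does not exclude faster and faster oscillations on the time scale $t\sim L$.

\paragraph{Main results.}
Let $F$ and $G$ be analytic. We impose no hyperbolicity or transversality condition.
\begin{enumerate}[label=(\Roman*)]
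\item \emph{Uniform length of orbits} (Theorem~\ref{THM:LEN}). For every $R$ there is a constant $C$ such that
\[
\length_{H^1(\Omega)\times H^1(\Gamma)}\big((u,v);[1,\infty)\big)\le C
\]
for all $L\in[0,\infty]$ and all solutions of mass $m$ and initial energy at most $R$.
\item \emph{The limit $L\to\infty$} (Theorems~\ref{THM:CHAIN} and \ref{THM:SLOW}, Corollary~\ref{COR:ATT}). Along subsequences, whole orbits converge to chains in which LW orbits alternate, a bounded number of times, with curves in $\NN^\infty_m$. The attractors $\mathcal A^L_m$ accumulate only on chains that start and end in $\NN_m$. In the time $s=t/L$, the limiting bulk mass is piecewise either constant or a solution of $p'=-|\Gamma|\,c'(p)$, where $c$ is one of finitely many energy branches.
\end{enumerate}
Both results come from Theorem~\ref{THM:MAIN}, which is not tied to \eqref{CH}. In its simplest form it concerns the gradient flow of a function $f(y,z)$ that is definable in an o-minimal structure, with $y\in\R$ and with $z$ in a bounded subset of $\R^n$. It says that \emph{the length of $z(t)$ is bounded, however far $y(t)$ travels}, and that the bound is uniform in definable families. This also settles two general questions on gradient flows.
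\begin{enumerate}[label=(\Roman*),start=3]
\item \emph{Time-dependent energies} (Corollary~\ref{COR:TIME}, Theorem~\ref{THM:TIME}). If $f$ is definable and $C^1$, then every bounded solution of $\dot z=-\nabla_zf(t,z)$ has finite length. The same holds for precompact solutions of analytic gradient flows in infinite dimensions whose parameters depend definably on time. The known extensions \cite{HT,CJ} of the theorems of \L ojasiewicz \cite{Loj} and Simon \cite{Simon} admit perturbations of arbitrary form, but for a perturbation of size $t^{-\alpha}$ they need $\alpha>1$. Here every $\alpha>0$ is allowed, and so is $1/\log t$. We also obtain a $BV$ bound, uniform in $\nu>0$, for the singular limit $\nu\dot z=-\nabla_zf(t,z)$. This limit was studied in \cite{Zanini,AR} under transversality conditions or for isolated critical points.
\item \emph{Thom's gradient conjecture in o-minimal structures} (Theorem~\ref{THM:THOM}). If a gradient trajectory of a definable $C^1$ function converges to a point, then its secants through that point converge. For analytic functions this is the theorem of Kurdyka, Mostowski and Parusi\'nski \cite{KMP}. Kurdyka and Parusi\'nski \cite{KP} extended it to polynomially bounded structures, and to arbitrary structures in dimension two. To our knowledge, the general case was open.
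\end{enumerate}

\paragraph{Comparison with the \L ojasiewicz method.}
The classical argument bounds the speed by the derivative of a function of the energy $e$. We bound it by a differential form $\omega$ on the $(e,y)$-plane which need not be closed. By o-minimality, $\mathrm d\omega$ has a constant sign on each of finitely many cells. Green's theorem then reduces the integral of $\omega$ along the unknown trajectory to integrals along definable curves, and these are bounded.

Several ingredients have predecessors. Selecting points of minimal slope and using the finite length of definable curves goes back to Kurdyka \cite{Kurdyka} and to D'Acunto and Kurdyka \cite{DK}. The small correction $\ell^2$ in our form \eqref{OMEGA} plays the role of the term $r^\alpha$ in the control function of \cite{KMP}. The passage to infinite dimensions builds on Simon's Lyapunov--Schmidt reduction \cite{Simon,Chill}.

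\paragraph{Contents of this paper.}
Section~\ref{SEC:PRE} fixes the setting and lists the facts on o-minimal structures that we need. Section~\ref{SEC:TAME} contains the general length estimate and the proofs of (III) and (IV). In Section~\ref{SEC:WP} we recall the well-posedness of \eqref{CH} and estimate the speed of solutions uniformly in $L$. The results (I) and (II) are proved in Sections~\ref{SEC:LEN} and \ref{SEC:LIM}.

\paragraph{Further related results.}
Convergence to equilibrium for the classical Cahn--Hilliard equation was proved in \cite{RH}. The long-time behavior of the LW model is treated in \cite{LW,MW}. System \eqref{CH} with singular potentials is studied in \cite{LvWu1,LvWu2}, and a non-autonomous convective variant in \cite{KPSY}. A survey is given in \cite{Wu}.

\section{Preliminaries and basic tools}\label{SEC:PRE}

\paragraph{Notation.}
\begin{enumerate}[label=(N\arabic*)]
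\item Bold letters denote bulk--surface pairs, such as $\bu=(u,v)$ and $\bmu=(\mu,\theta)$, and $\nabla\bu:=(\nabla u,\nabla_\Gamma v)$. We set $\LL^2=L^2(\Omega)\times L^2(\Gamma)$, with norm $\norm\cdot$ and inner product $(\cdot,\cdot)$, and
\begin{gather*}
\HH^k=H^k(\Omega)\times H^k(\Gamma),\qquad \VV^k=\{\bu\in\HH^k: u|_\Gamma=v\},\\
\WW_m=\Big\{\bu\in\VV^1:\beta\int_\Omega u\dd x+\int_\Gamma v\dd\Gamma=m\Big\},\qquad P(\bu)=\int_\Omega u\dd x .
\end{gather*}
On $\WW_0$, the norms $\norm{\nabla\,\cdot\,}$ and $\norm\cdot_{\HH^1}$ are equivalent.
\item For a map $w$ from an interval $I$ to a normed space $X$, we write $\length_X(w;I)$ for its total variation. The Hausdorff semidistance is $\dist_X(A,B)=\sup_{a\in A}\inf_{b\in B}\norm{a-b}_X$.
\end{enumerate}

\paragraph{Assumptions.} Whenever \eqref{CH} is considered, we assume the following.
\begin{enumerate}[label=(A\arabic*)]
\item $\Omega\subset\R^d$, $d\in\{2,3\}$, is a bounded domain with connected boundary of class $C^3$. The numbers $\beta>0$ and $m\in\R$ are fixed.
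\item $F$ and $G$ are non-negative and real analytic on $\R$.
\item $F=F_1+F_2$ with $F_1,F_2\in C^2(\R)$, where $F_1\geq0$ and $F_2'$ is Lipschitz continuous. For some $r\in(2,4]$ and $c,C>0$,
\begin{gather*}
c|s|^r-C\le F(s)\le C(1+|s|^r),\qquad c|s|^{r-1}-C\le|F'(s)|\le C(1+|s|^{r-1}),\\
0\le F_1''(s)\le C(1+|s|^{r-2}).
\end{gather*}
The same holds for $G$ with some exponent in $(2,\infty)$.
\end{enumerate}
The conditions on $F$ and $G$ are those of the convergence theorem in \cite{GKY}. No relation between $F$ and $G$ is required.

\paragraph{Preliminaries.} Let $L\in(0,\infty)$ and $\eps:=(|\Gamma|/L)^{1/2}$.
\begin{enumerate}[label=(P\arabic*)]
\item For $\bze=(\zeta,\xi)\in\HH^1$ let $\JJ(\bze)=|\Gamma|^{-1}\int_\Gamma(\beta\xi-\zeta)\dd\Gamma$. We define two symmetric bilinear forms by
\begin{align*}
[\bze,\bze]_L&=\norm{\nabla\bze}^2+\tfrac1L\norm{\beta\xi-\zeta-\JJ(\bze)}_{L^2(\Gamma)}^2,\\
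(\bze,\bze)_L&=\norm{\nabla\bze}^2+\tfrac1L\norm{\beta\xi-\zeta}_{L^2(\Gamma)}^2=[\bze,\bze]_L+\eps^2\JJ(\bze)^2 ,
\end{align*}
and we put $(\bze,\bze)_\infty=\norm{\nabla\bze}^2$.
\item With $(\cdot,\cdot)_L$, the quotient $\HH^1/\R(\beta,1)$ is a Hilbert space. Its dual contains $\WW_0$ through the $\LL^2$ pairing. We write $\norm\cdot_*$ and $(\cdot,\cdot)_*$ for the dual norm and inner product, which depend on $L$. Pairing $\bphi=(\phi,\phi|_\Gamma)\in\WW_0$ with $(\beta\phi,\phi|_\Gamma)$ gives, as in \cite[Lem.~2.3]{GKY},
\begin{equation}\label{INT}
\norm{\bphi}^2\le C\norm{\nabla\bphi}\,\norm{\bphi}_*\qquad\text{with $C$ independent of $L$.}
\end{equation}
\item We fix $\bpsi\in\WW_0\cap\VV^2$ with $P(\bpsi)=1$. The functional $\bze\mapsto\JJ(\bze)+(\bpsi,\bze)$ vanishes on all pairs of constants. By Poincar\'e's inequality on $\Omega$ and on $\Gamma$,
\begin{equation}\label{PSI}
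|\JJ(\bze)+(\bpsi,\bze)|\le C\norm{\nabla\bze}\qquad\text{for all }\bze\in\HH^1 .
\end{equation}
\end{enumerate}

\paragraph{O-minimal structures.}
An \emph{o-minimal structure} is a collection of subsets of the spaces $\R^n$, called \emph{definable} sets. It contains the semialgebraic sets and is stable under Boolean operations, products and projections, and the definable subsets of $\R$ are the finite unions of points and intervals. A map is definable if its graph is. A family $(A_\lambda)$ of sets, or of maps, is definable if $\{(\lambda,x):x\in A_\lambda\}$ is. Any set described by a first-order formula in definable data is definable. This covers suprema, minimizers and derivatives. We use the following standard facts, see \cite{vdD,vdDM}.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O:CELL} \emph{Cell decomposition.} Let $k\ge1$, and let finitely many definable sets and functions on $\R^n$ be given. Then $\R^n$ has a finite partition into definable $C^k$ cells such that each set is a union of cells and each function is $C^k$ on each cell. Non-empty fibers of cells over the first coordinates are cells. A cell in $\R^2$ is a point, a vertical open interval, the graph of a $C^k$ function over an open interval, or the open band between two such graphs (one or both of which may be replaced by $\pm\infty$).
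\item\label{O:CHOICE} \emph{Choice.} A definable family of non-empty sets has a definable selection.
\item\label{O:MON} \emph{Monotonicity.} Let $c_\lambda:I_\lambda\to\R^n$, $I_\lambda\subset\R$, be a definable family. Then $I_\lambda$ splits into points and open intervals on which all components of $c_\lambda$ are $C^1$ and monotone, and the number of pieces is bounded in $\lambda$. In particular, $\sup_\lambda\int_{I_\lambda}|c_\lambda'|<\infty$ if the maps $c_\lambda$ are uniformly bounded.
\item\label{O:SARD} A definable $C^1$ function on an open set has finitely many critical values.
\item\label{O:EXP} There is an o-minimal structure $\Ran$ in which the restriction to a compact box of any function analytic near that box is definable. Every o-minimal structure is contained in one in which $\exp:\R\to\R$ is definable \cite{Speissegger}.
\end{enumerate}

\section{Gradient flows with one slow variable}\label{SEC:TAME}

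In this section, ``definable'' refers to an arbitrary fixed o-minimal structure.

\subsection{Integration of definable forms in the plane}

In the next lemma the form is definable but need not be continuous, while the curve need not be definable.

\begin{lemma}[Integrals along monotone curves]\label{LEM:GREEN}
Let $\omega_\lambda=A_\lambda\dd e+B_\lambda\dd y$ be a definable family of differential forms on bounded sets $D_\lambda\subset\R^2$. Assume that
\begin{equation}\label{TAME}
\sup_{\lambda,\nu}\int\big|\omega_\lambda(c_{\lambda,\nu}')\big|<\infty\quad\text{for every definable family of $C^1$ arcs $c_{\lambda,\nu}$ in $D_\lambda$.}
\end{equation}
Then there is a constant $C$, independent of $\lambda$, with the following property. If $c=(e,y):[t_0,t_1]\to D_\lambda$ is absolutely continuous, $e$ is monotone and $\omega_\lambda(\dot c)\ge0$ a.e., then
\[
\int_{\{\dot e\ne0\}}\omega_\lambda(\dot c)\dd t\le C .
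\]
\end{lemma}

\begin{proof}
Let $H_\lambda=\partial_eB_\lambda-\partial_yA_\lambda$ where these derivatives exist, and $H_\lambda=0$ elsewhere. We apply \ref{O:CELL} in the variables $(\lambda,e,y)$. This partitions each $D_\lambda$ into a bounded number of cells, depending definably on $\lambda$, on which $A_\lambda$ and $B_\lambda$ are $C^1$ and $H_\lambda$ has constant sign. It suffices to bound the contribution of the times that $c$ spends in one cell $D$. We omit the index $\lambda$.

If $D$ lies in a line $\{e=\mathrm{const}\}$, then $\dot e=0$ at almost all of these times. If $D$ is a graph $\{y=\alpha(e)\}$, then $\dot c=(1,\alpha'(e))\,\dot e$ at almost all of them. As $e$ is monotone, the contribution is at most $\int|A+B\alpha'|\dd e$, which is bounded by \eqref{TAME}.

Now let $D=\{e_-<e<e_+,\ \alpha_-(e)<y<\alpha_+(e)\}$. For $\delta\in(0,\frac12)$ put
\[
e_\pm^\delta=e_\pm\mp\delta(e_+-e_-),\qquad\alpha^\delta_\pm=\alpha_\pm\mp\delta(\alpha_+-\alpha_-),
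\]
and let $D^\delta=\{e^\delta_-\le e\le e^\delta_+,\ \alpha^\delta_-(e)\le y\le\alpha^\delta_+(e)\}$, a compact subset of $D$. By \eqref{TAME}, there is $C_0$, independent of $\lambda$ and $\delta$, which bounds the integral of $|\omega|$ over the upper arc, the lower arc and every vertical segment of $D^\delta$. Since $H$ has constant sign, Green's theorem gives
\[
\iint_{D^\delta}|H|=\Big|\oint_{\partial D^\delta}\omega\,\Big|\le4C_0 .
\]
The function $\Psi(e,y)=\int_{\alpha_-^\delta(e)}^yB(e,r)\dd r$ is $C^1$ near $D^\delta$, and $|\Psi|\le C_0$ on $D^\delta$. Moreover,
\[
\omega=\mathrm d\Psi+W\dd e,\qquad W(e,y)=\big(A+B\,(\alpha_-^\delta)'\big)\big(e,\alpha_-^\delta(e)\big)-\int_{\alpha^\delta_-(e)}^yH(e,r)\dd r ,
\]
so that $\int\max_y|W(e,y)|\dd e\le5C_0$.

The times with $e(t)\in[e^\delta_-,e^\delta_+]$ form an interval. On it, let $\tilde c=(e,\tilde y)$, where $\tilde y(t)$ is the point of $[\alpha^\delta_-(e(t)),\alpha_+^\delta(e(t))]$ closest to $y(t)$. This is an absolutely continuous curve in $D^\delta$ with monotone first component. Hence $|\int\omega(\dot{\tilde c})\dd t|\le2C_0+5C_0$. As in the case of graphs, the times at which $\tilde c$ lies on the upper or lower arc contribute at most $2C_0$ in absolute value. At the remaining times, $\tilde c$ coincides locally with $c$. The integral of $\omega(\dot c)$ over these remaining times is thus at most $9C_0$. As $\delta\downarrow0$, they increase to $\{t:c(t)\in D\}$, and monotone convergence completes the proof.
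\end{proof}

\subsection{The length estimate}

\begin{definition}[Tame family]
A \emph{tame family} consists of definable families of compact sets $Z_\lambda\subset\R\times\R^n$ and of $C^1$ functions $f_\lambda=f_\lambda(y,z)$, each defined on an open neighborhood of $Z_\lambda$, such that $|z|$ is bounded on $Z_\lambda$ uniformly in $\lambda$. We write $J_\lambda$ for the projection of $Z_\lambda$ to the $y$-axis and $\Delta_\lambda$ for the diameter of $J_\lambda$.
\end{definition}

No uniform bound on $\Delta_\lambda$, on $f_\lambda$ or on its derivatives is assumed.

\begin{theorem}[Length estimate with one slow variable]\label{THM:MAIN}
For every tame family and every $M\ge1$ there is a constant $C$ such that the following holds for all $\lambda$. Let $e,y:[t_0,t_1]\to\R$ be absolutely continuous and let $g:[t_0,t_1]\to[0,\infty)$ be measurable. Suppose that for a.e.\ $t$ there exist a point $(y(t),z)\in Z_\lambda$ and a number $\kappa\in[\frac12,2]$ such that, at this point,
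\begin{equation}\label{HYP}
e=f_\lambda,\qquad|\nabla_zf_\lambda|\le Mg,\qquad\dot y=-\kappa\,\partial_yf_\lambda,\qquad\dot e=\partial_yf_\lambda\;\dot y-g^2 .
\end{equation}
Then
\[
\int_{t_0}^{t_1}\Big(g+\frac{|\dot y|}{1+\Delta_\lambda}\Big)\dd t\le C .
\]
\end{theorem}

A gradient trajectory $(y,z)$ of $f_\lambda$ satisfies \eqref{HYP} with $g=|\dot z|$ and $M=\kappa=1$. In general, however, the points $z$ are not required to form a curve. This freedom will give access to infinite dimensions.

\begin{proof}
All objects constructed below depend definably on $\lambda$, and all constants are independent of $\lambda$. We omit this index.

\emph{Step 1: The oscillation of $\partial_yf$ on level sets.}
For $y\in J$, call $(z_1,z_2)$ a \emph{pair over $y$} if $(y,z_1),(y,z_2)\in Z$ and $f(y,z_1)=f(y,z_2)$. Let $k(y)$ be the supremum of all $\tau\in[0,1]$ for which some pair over $y$ violates the inequality
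\begin{equation}\label{OSC}
|\partial_yf(y,z_1)-\partial_yf(y,z_2)|\le\tau\big(|\nabla_zf(y,z_1)|+|\nabla_zf(y,z_2)|\big),
\end{equation}
with $\sup\emptyset=0$. If $k(y)<1$, then all pairs over $y$ satisfy \eqref{OSC} with $\tau=k(y)$. We claim that
\begin{equation}\label{KINT}
\int_Jk(y)\dd y\le C .
\end{equation}
On $\{k>0\}$, use \ref{O:CHOICE} to select pairs $(z_1(y),z_2(y))$ that violate \eqref{OSC} with $\tau=k(y)/2$. Except at finitely many $y$, we may differentiate the identity $f(y,z_1(y))=f(y,z_2(y))$. This shows that the selected pair satisfies \eqref{OSC} with $\tau=|z_1'|+|z_2'|$. Hence $k\le2(|z_1'|+|z_2'|)$, and \eqref{KINT} follows from \ref{O:MON}. Consequently, the positive function
\[
\ell(y):=\min\Big\{1,\ 24Mk(y)+\frac1{1+\Delta}\Big\}
\]
satisfies $\int_J\ell\dd y\le C$.

\emph{Step 2: The differential form.}
Let $D=\{(f(y,z),y):(y,z)\in Z\}$, which is compact. For $(e,y)\in D$ put
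\[
\gamma(e,y)=\min\big\{|\nabla_zf(y,z)|+\ell(y)\,|\partial_yf(y,z)|\ :\ (y,z)\in Z,\ f(y,z)=e\big\}.
\]
Select a minimizer $z_*(e,y)$ by \ref{O:CHOICE}, and let $b(e,y)=\partial_yf(y,z_*(e,y))$. We define
\begin{equation}\label{OMEGA}
\omega=\frac{(1-\ell^2)\,b\dd y-\mathrm de}{\gamma}\quad\text{on }\{\gamma>0\},\qquad\omega=0\quad\text{on }\{\gamma=0\}.
\end{equation}
To verify \eqref{TAME}, let $c=(e,y)$ belong to a definable family of $C^1$ arcs in $D$, and let $\bar z=z_*\circ c$. Differentiating $e=f(y,\bar z)$ gives $e'=by'+\nabla_zf\cdot\bar z'$ except at finitely many points. At $(y,\bar z)$ we have $|\nabla_zf|\le\gamma$ and $\ell|b|\le\gamma$. Where $\gamma>0$, it follows that
\[
|\omega(c')|=\gamma^{-1}\big|\ell^2by'+\nabla_zf\cdot\bar z'\big|\le\ell(y)\,|y'|+|\bar z'| .
\]
By \ref{O:MON}, the integral of $|\bar z'|$ is bounded in the family, and $y$ has a bounded number of intervals of monotonicity. Since $\int_J\ell\dd y\le C$, this proves \eqref{TAME}.

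\emph{Step 3: The form dominates the speed.}
Now let $c=(e,y)$ be the curve in the theorem. It takes its values in the closed set $D$. Fix a time at which \eqref{HYP} holds, and put
\[
a=\partial_yf(y,z),\qquad h=g+\ell|a| .
\]
Then $\dot e=-g^2-\kappa a^2$. Thus $e$ is non-increasing, and $h=0$ whenever $\dot e=0$. By the minimality of $z_*$, we have $\gamma\le Mh$. We compute
\begin{equation}\label{KEY}
(1-\ell^2)\,b\,\dot y-\dot e=g^2+\kappa\ell^2a^2-\kappa(1-\ell^2)(b-a)a .
\end{equation}
Since $\kappa\ge\frac12$, the first two terms add up to at least $h^2/3$. The last term vanishes if $\ell=1$. If $\ell<1$, then $k\le\ell/(24M)<1$, and \eqref{OSC} for the pair $(z,z_*)$ yields
\[
|b-a|\le\frac{\ell}{24M}(Mg+\gamma)\le\frac{\ell h}{12},\qquad\text{so that}\qquad\kappa\,|b-a|\,|a|\le\frac{h^2}6 .
\]
In both cases, \eqref{KEY} is at least $h^2/6$. Where $\gamma>0$, we obtain
\begin{equation}\label{DOM}
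\omega(\dot c)\ge\frac h{6M}\ge\frac1{12M}\Big(g+\frac{|\dot y|}{1+\Delta}\Big).
\end{equation}
Where $\gamma=0$, the number $e(t)$ is one of the finitely many critical values of $f$, see \ref{O:SARD}. At almost all such times $\dot e=0$, and hence $h=0$. Therefore \eqref{DOM} holds a.e., and its right-hand side vanishes a.e.\ on $\{\dot e=0\}$. The assertion now follows from Lemma~\ref{LEM:GREEN}.
\end{proof}

\subsection{Consequences in finite dimensions}

For an open subset $O$ of a Euclidean space and $\delta>0$, let $O^\delta$ be the set of points $w$ with $|w|\le1/\delta$ such that the open ball $B_\delta(w)$ lies in $O$. These sets are compact, and every compact subset of $O$ lies in one of them. If $O$ varies in a definable family, then so does $O^\delta$.

\begin{corollary}[Time-dependent energies]\label{COR:TIME}\mbox{}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every tame family $f_\lambda=f_\lambda(t,z)$ and every $M\ge1$ there is a constant $C$ with the following property. Let $e$ be absolutely continuous and $g\ge0$ measurable on $[t_0,t_1]$. Suppose that for a.e.\ $t$ there is a point $(t,z)\in Z_\lambda$ at which
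\[
e=f_\lambda,\qquad|\nabla_zf_\lambda|\le Mg,\qquad\dot e=\partial_tf_\lambda-g^2 .
\]
Then $\int_{t_0}^{t_1}g\dd t\le C$.
\item Let $f_\lambda:O_\lambda\to\R$ be a definable family of $C^1$ functions on open subsets of $\R\times\R^n$, and let $R>0$. Then all solutions of $\dot z=-\nabla_zf_\lambda(t,z)$ with $|z|\le R$, on any time interval, have length bounded by one constant independent of $\lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The functions $\tilde f_{\lambda,A}(y,z)=f_\lambda(y/A,z)-Ay$ on the sets $\{(At,z):(t,z)\in Z_\lambda\}$ form a tame family with parameters $\lambda$ and $A>0$. Given $\lambda$, choose $A$ with $A^2\ge2\max_{Z_\lambda}|\partial_tf_\lambda|$. Put $y(t)=At$ and $\tilde e(t)=e(t)-A^2t$. Since $\partial_y\tilde f_{\lambda,A}=\partial_tf_\lambda/A-A$, the triple $(\tilde e,y,g)$ satisfies \eqref{HYP} with $\kappa=(1-\partial_tf_\lambda/A^2)^{-1}\in[\frac23,2]$. The constant in Theorem~\ref{THM:MAIN} depends neither on $\lambda$ nor on $A$.

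(b) Apply (a) on compact time intervals, with $g=|\dot z|$ and $Z_{\lambda,\delta}=O_\lambda^\delta\cap\{|z|\le R\}$.
\end{proof}

\begin{remark}
Applied to the family $f/\nu$, part (b) bounds the length of solutions of $\nu\dot z=-\nabla_zf(t,z)$ uniformly in $\nu>0$. Definability in $t$ cannot be replaced by analyticity: the bounded function $z=\sin\log t$ solves $\dot z=-\partial_zf$ for $f=-z\,t^{-1}\cos\log t$.
\end{remark}

\begin{theorem}[The gradient conjecture in o-minimal structures]\label{THM:THOM}
Let $f:U\to\R$ be a definable $C^1$ function on an open set $U\subset\R^n$. There is a constant $C$ such that, for every $x_0\in\R^n$ and every solution $x:I\to U\setminus\{x_0\}$ of $\dot x=-\nabla f(x)$, the curve
\[
t\mapsto\frac{x(t)-x_0}{|x(t)-x_0|}
\]
has length at most $C$. In particular, it has a limit at each end of the interval $I$. The constant can be chosen uniformly for $f$ in a definable family.
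\end{theorem}

\begin{proof}
By \ref{O:EXP}, we may assume that $\exp$ is definable. Let
\[
\tilde f(y,z)=f\big(x_0+\exp(y)\,z/|z|\big)
\]
on the open set $O$ where this expression makes sense. Together with the sets $O^\delta\cap\{|z|=1\}$, these functions form a tame family. Its parameters are $x_0$, $\delta$ and any parameters of $f$.

Write $x-x_0=\exp(y)z$ with $|z|=1$, and let $\nabla'f=\nabla f-(z\cdot\nabla f)z$. Then
\[
\partial_y\tilde f=\exp(y)\,z\cdot\nabla f,\quad\nabla_z\tilde f=\exp(y)\nabla'f,\quad\dot y=-\exp(-y)\,z\cdot\nabla f,\quad\dot z=-\exp(-y)\nabla'f .
\]
After the change of time $\mathrm d\tau=\exp(-2y)\dd t$, the curve $(y,z)$ is therefore a gradient trajectory of $\tilde f$. Theorem~\ref{THM:MAIN} bounds the length of $z$ on every compact subinterval of $I$ by the same constant.
\end{proof}

\subsection{Analytic energies in infinite dimensions}

Let $X$ be a Banach space continuously embedded in a Hilbert space $Y$. We call $\EE:X\times\R^r\to\R$ \emph{admissible} if it is analytic and there is an analytic map $\MM:X\times\R^r\to Y$ such that
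\begin{itemize}
\item $D_x\EE(x,p)\phi=(\MM(x,p),\phi)_Y$ for all $\phi\in X$;
\item $D_x\MM(x,p):X\to Y$ is a Fredholm operator of index zero whenever $\MM(x,p)=0$.
\end{itemize}
This is the usual setting of the \L ojasiewicz--Simon inequality, with an additional parameter $p$.

\begin{lemma}[A finite-dimensional model]\label{LEM:MODEL}
Let $\EE$ be admissible, let $K\subset X\times\R^r$ be compact and let $A>0$. Then there exist a compact semialgebraic set $Z\subset\R^r\times\R^n$, an analytic function $f$ near $Z$ that is definable in $\Ran$, and a constant $M$ with the following property. For all $(x,p)\in K$ and all $a\in\R^r$ with $|a|\le A$, there is a point $(p,z)\in Z$ at which
\[
f=\EE(x,p),\qquad\nabla_pf=a,\qquad|\nabla_zf|\le M\big(\norm{\MM(x,p)}_Y+|a-\nabla_p\EE(x,p)|\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Local approximation.}
Let $(x_0,p_0)\in K$. We claim that there is a function $\varphi(p,\xi)$, analytic near a finite-dimensional compact box $B$, with the following property. For every $(x,p)$ near $(x_0,p_0)$ there is a point $(p,\xi)\in B$ at which
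\begin{equation}\label{LS}
|\varphi-\EE(x,p)|\le C\gamma^2,\qquad|\nabla_\xi\varphi|+|\nabla_p\varphi-\nabla_p\EE(x,p)|\le C\gamma,\qquad\text{where }\gamma:=\norm{\MM(x,p)}_Y .
\end{equation}
If $\MM(x_0,p_0)\ne0$, then $\gamma$ is locally bounded below, and we take $\varphi=0$.

Otherwise, let $T=D_x\MM(x_0,p_0)$ and let $\Pi$ be the $Y$-orthogonal projection onto the finite-dimensional space $\ker T$. The form $(T\phi,\phi')_Y=D_x^2\EE(\phi,\phi')$ is symmetric, so the range of $T$ is orthogonal to $\ker T$. Hence $T+\Pi:X\to Y$ is injective. As its index is zero, it is an isomorphism. By the analytic implicit function theorem, the equation $\MM(x,p)+\Pi(x-x_0)=w$ is locally equivalent to $x=\Theta(w,p)$ with $\Theta$ analytic. We set $\varphi(p,\xi)=\EE(\Theta(\xi,p),p)$ for small $\xi\in\ker T$.

Given $(x,p)$, take $\xi=\Pi(x-x_0)$ and $\tilde x=\Theta(\xi,p)$. Since $x=\Theta(\xi+\MM(x,p),p)$, we have $\norm{x-\tilde x}_X\le C\gamma$. Consequently, $\norm{\MM(\cdot,p)}_Y\le C\gamma$ on the segment from $x$ to $\tilde x$. Integration along this segment gives the first estimate in \eqref{LS}. The second follows from the chain rule and the local Lipschitz continuity of $\nabla_p\EE$.

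\emph{Step 2: Exact matching.}
With new variables $\eta,\eta'\in\R$ and $\zeta,\zeta'\in\R^r$, put $z=(\xi,\eta,\eta',\zeta,\zeta')$ and
\[
f(p,z)=\varphi(p,\xi)+\eta\eta'+\zeta\cdot(p-\zeta').
\]
Choose $\eta,\eta'$ with $|\eta|=|\eta'|$ and $\eta\eta'=\EE(x,p)-\varphi(p,\xi)$. Further, choose $\zeta'=p$ and $\zeta=a-\nabla_p\varphi(p,\xi)$. Then $(p,z)$ stays in a fixed compact box, $f=\EE(x,p)$ and $\nabla_pf=a$. By \eqref{LS}, the gradient $\nabla_zf=(\nabla_\xi\varphi,\eta',\eta,0,-\zeta)$ obeys the asserted bound.

Finally, cover $K$ by finitely many of the neighborhoods from Step~1. After adding dummy variables, the corresponding boxes lie in the same space, and translations in a dummy variable make them disjoint. Let $Z$ be their union, and let $f$ be given on a slightly larger open box around each of them by the formula above.
\end{proof}

\begin{theorem}[Simon's theorem for time-dependent energies]\label{THM:TIME}
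Let $\EE$ be admissible, let $K\subset X\times\R^r$ be compact and let $M\ge1$. Let $p_\lambda:I_\lambda\to\R^r$ be a family of $C^1$ curves on open intervals, definable in an o-minimal structure that contains $\Ran$. Then there is a constant $C$ such that the following holds for all $\lambda$ and all $[t_0,t_1]\subset I_\lambda$. If $(x(t),p_\lambda(t))\in K$, the function $e(t)=\EE(x(t),p_\lambda(t))$ is absolutely continuous, and
\[
\dot e=\nabla_p\EE(x,p_\lambda)\cdot\dot p_\lambda-g^2,\qquad\norm{\MM(x,p_\lambda)}_Y\le Mg\qquad\text{a.e.\ on }[t_0,t_1]
\]
for a measurable function $g\geq0$, then $\int_{t_0}^{t_1}g\dd t\le C$.
\end{theorem}

\begin{proof}
Use Lemma~\ref{LEM:MODEL} with $a=\nabla_p\EE(x,p)$, which is bounded on $K$. The functions $f(p_\lambda(t),z)$ on the sets $\{(t,z):t_0\le t\le t_1,\ (p_\lambda(t),z)\in Z\}$ form a tame family with parameters $(\lambda,t_0,t_1)$. Now apply Corollary~\ref{COR:TIME}(a).
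\end{proof}

For solutions $x\in W^{1,1}_{\mathrm{loc}}(I_\lambda;X)$ of $\dot x=-\MM(x,p_\lambda(t))$, the differential relations hold with $g=\norm{\dot x}_Y$. Solutions that remain in $K$ therefore have finite length in $Y$ and converge. Admissible choices are, for example, $p(t)=t^{-\alpha}$, $p(t)=1/\log t$, and the family $p_\nu(t)=p(\nu t)$ for any definable $C^1$ curve $p$.

\section{Well-posedness and estimates uniform in the kinetic rate}\label{SEC:WP}

We return to \eqref{CH}. For $\bu\in\VV^2$, let
\[
\bmu(\bu)=\big(-\Delta u+F'(u),\ -\Delta_\Gamma v+G'(v)+\partial_{\mathbf n}u\big).
\]
The energy is of class $C^1$ on $\VV^1$, and $E'(\bu)\bphi=(\bmu(\bu),\bphi)$ for $\bu\in\VV^2$ and $\bphi\in\VV^1$. If $\bmu(\bu)\in\HH^1$, we set $j(\bu)=\JJ(\bmu(\bu))$. This is the mean value of $\beta\theta-\mu$ over $\Gamma$. The two sets of equilibria are
\[
\NN_m^\infty=\{\bu\in\WW_m\cap\VV^2:\nabla\bmu(\bu)=0\},\qquad\NN_m=\{\bu\in\NN^\infty_m:j(\bu)=0\}.
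\]

The following facts are known. For (a) and (b), see \cite[Thm.~3.1]{KLLM} and \cite[Thm.~3.1, Prop.~3.3]{GKY}. For (c), see \cite[Thm.~4.1]{KLLM}.

\begin{proposition}[Well-posedness, smoothing and finite-time limits]\label{PROP:WP}
Let $\bu_0\in\WW_m$ with $E(\bu_0)\le R$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $L\in(0,\infty)$, system \eqref{CH} has a unique global weak solution with $\bu(0)=\bu_0$. For every $T>0$, it belongs to $C([0,T];\WW_m)\cap L^2(0,T;\HH^3)\cap H^1(0,T;(\HH^1)')$. It satisfies $E(\bu(t))\le R$ and
\begin{equation}\label{WF}
\langle\partial_t\bu,\bze\rangle=-(\bmu(\bu),\bze)_L\qquad\text{for all $\bze\in\HH^1$ and a.e.\ $t$.}
\end{equation}
\item There is a constant $C_R$, independent of $L$ and $\bu_0$, such that $\norm{\bu(t)}_{\HH^3}\le C_R$ for $t\ge\frac12$.
\item For every $t$, the function $u(t)$ converges in $L^2(\Omega)$ to the bulk component of the unique weak solution of the GMS model as $L\to0$, and of the LW model as $L\to\infty$.
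\end{enumerate}
\end{proposition}

From now on we fix $R$. Constants may depend on $\Omega,\beta,m,F,G$ and $R$, but not on $L$. For $t\ge\frac12$, the solutions lie in
\[
\KK=\{\bu\in\WW_m\cap\HH^3:E(\bu)\le R,\ \norm\bu_{\HH^3}\le C_R\}.
\]
This set is compact in $\HH^2$, so on $\KK$ the convergence of $u$ in $L^2(\Omega)$ is equivalent to the convergence of $\bu$ in $\HH^2$. The map $\bmu$ is continuous from $\KK$ to $\LL^2$ and bounded in $\HH^1$, hence weakly continuous into $\HH^1$. In particular, $j$ is continuous and $\norm{\nabla\bmu(\cdot)}$ is lower semicontinuous on $\KK$.

Along a solution with $L\in(0,\infty)$ we write $\bmu=\bmu(\bu(t))$, $j=j(\bu(t))$, $p=P(\bu(t))$ and
\begin{equation}\label{RHO}
g=[\bmu,\bmu]_L^{1/2}\ge\norm{\nabla\bmu},\qquad\varrho=g+\frac{\eps^2}{1+\eps}\,|j| ,\qquad\text{where }\eps^2=\frac{|\Gamma|}{L}.
\end{equation}
The square root of the dissipation is comparable to $g+\eps|j|$. The next lemma shows that the speed is controlled by $\varrho$, which can be much smaller when $L$ is large.

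\begin{lemma}[Uniform estimate of the speed]\label{LEM:SPEED}
Let $L\in(0,\infty)$ and $E(\bu_0)\le R$. Then $\bu\in H^1_{\mathrm{loc}}((\frac12,\infty);\HH^1)$, and for a.e.\ $t>\frac12$,
\begin{gather}
\dot p=\eps^2j,\qquad\frac{\mathrm d}{\mathrm dt}E(\bu)=-g^2-\eps^2j^2,\label{ID}\\
\int_t^{t+1}\norm{\partial_t\bu}_{\HH^1}^2\dd\tau\le C\varrho(t)^2 .\label{SPEED}
\end{gather}
\end{lemma}

\begin{proof}
Testing \eqref{WF} with $(1,0)$ gives $\dot p=\eps^2j$. Moreover, \eqref{WF} says that $-\bmu$ is the Riesz representative of $\partial_t\bu$. Hence
\begin{equation}\label{GF}
\norm{\partial_t\bu}_*^2=g^2+\eps^2j^2,\qquad(\partial_t\bu,\bphi)_*=-E'(\bu)\bphi\quad\text{for all }\bphi\in\WW_0 .
\end{equation}
We decompose elements of the dual space as $\bphi=\bphi^\perp+q\bpsi$ with $(\bphi^\perp,\bpsi)_*=0$, and we set $\norm\bphi_\diamond^2=\norm{\bphi^\perp}_*^2+q^2$. By \eqref{INT}, we have $\norm\bpsi_*\ge c>0$. Therefore $\norm\cdot_\diamond\le C\norm\cdot_*$, while $\norm\bpsi_\diamond=1$. We first show that
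\begin{equation}\label{DIAM}
\norm{\partial_t\bu}_\diamond\le C\varrho .
\end{equation}
For $\eps\ge1$, this follows from \eqref{GF}. For $\eps\le1$, we write
\[
\langle\partial_t\bu-\dot p\,\bpsi,\bze\rangle=-[\bmu,\bze]_L-\dot p\,\big(\JJ(\bze)+(\bpsi,\bze)\big).
\]
By \eqref{PSI}, this gives $\norm{\partial_t\bu-\dot p\,\bpsi}_*\le g+C|\dot p|$. Thus $\norm{\partial_t\bu}_\diamond\le C(g+|\dot p|)\le C\varrho$.

Now let $\bar\bu(t)=h^{-1}(\bu(t+h)-\bu(t))=\bar\bu^\perp+q\bpsi$ for $h>0$ and $t\ge\frac12$. The elements of $\KK$ are uniformly bounded functions, so \eqref{GF} implies
\[
\big|(\partial_t\bar\bu,\bphi)_*+(\nabla\bar\bu,\nabla\bphi)\big|\le C\norm{\bar\bu}\,\norm\bphi\qquad\text{for all }\bphi\in\WW_0 .
\]
The choices $\bphi=\bar\bu^\perp$ and $\bphi=\bpsi$ yield
\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm{\bar\bu^\perp}_*^2+\norm{\nabla\bar\bu^\perp}^2\le C\norm{\bar\bu^\perp}^2+C|q|\,\norm{\nabla\bar\bu^\perp},\qquad|\dot q|\le C\big(\norm{\nabla\bar\bu^\perp}+|q|\big).
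\]
Using \eqref{INT} and Young's inequality, we arrive at
\[
\frac{\mathrm d}{\mathrm dt}\norm{\bar\bu}_\diamond^2+c\norm{\bar\bu}_{\HH^1}^2\le C\norm{\bar\bu}_\diamond^2 .
\]
Gronwall's lemma gives $\int_t^{t+1}\norm{\bar\bu}^2_{\HH^1}\dd\tau\le C\norm{\bar\bu(t)}_\diamond^2$. For a.e.\ $t$, the right-hand side tends to $C\norm{\partial_t\bu(t)}^2_\diamond$ as $h\to0$. Together with \eqref{DIAM}, this proves the asserted regularity and \eqref{SPEED}. The energy identity now follows from the chain rule and \eqref{GF}.
\end{proof}

\section{A uniform bound for the length of orbits}\label{SEC:LEN}

We regard the bulk mass as the parameter $p$ in Lemma~\ref{LEM:MODEL}.

\begin{lemma}[A model for the free energy]\label{LEM:CHMODEL}
There exist a compact semialgebraic set $Z\subset\R\times\R^n$, an analytic function $f$ near $Z$ that is definable in $\Ran$, and $M\ge1$ with the following property. For every $\bu\in\KK$ there is a point $(P(\bu),z)\in Z$ at which
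\begin{equation}\label{MODEL}
f=E(\bu),\qquad\partial_pf=-j(\bu),\qquad|\nabla_zf|\le M\norm{\nabla\bmu(\bu)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y\subset\LL^2$ consist of the pairs whose components both have mean zero. Let $\Pi_Y$ be the orthogonal projection onto $Y$, and let $X=\VV^2\cap Y$. Fix $\bu_*\in\WW_m\cap\VV^2$ with $P(\bu_*)=0$. Every $\bu\in\WW_m\cap\VV^2$ can be written uniquely as $\bu=\bu_*+x+p\bpsi$ with $x\in X$, and then $p=P(\bu)$. We put
\[
\EE(x,p)=E(\bu),\qquad\MM(x,p)=\Pi_Y\bmu(\bu).
\]
These maps are analytic, because $\HH^2$ embeds in $C(\overline\Omega)\times C(\Gamma)$ and $F,G$ are analytic. Up to a compact operator, $D_x\MM$ equals
\[
X\to Y,\qquad(\phi,\phi|_\Gamma)\mapsto\Pi_Y\big(-\Delta\phi,\,-\Delta_\Gamma\phi+\partial_{\mathbf n}\phi\big).
\]
This operator is an isomorphism. Indeed, for each right-hand side in $Y$, the Lax--Milgram theorem gives a unique weak solution in $\VV^1\cap Y$. It solves the bulk--surface Poisson problem with this right-hand side plus a pair of constants, and hence lies in $\HH^2$ by \cite[Thm.~3.3]{KL}. Thus $\EE$ is admissible.

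We have $\partial_p\EE=(\bmu(\bu),\bpsi)$. Poincar\'e's inequality and \eqref{PSI} show that
\[
\norm{\MM}+|j(\bu)+\partial_p\EE|\le C\norm{\nabla\bmu(\bu)}\qquad\text{on }\KK .
\]
It remains to apply Lemma~\ref{LEM:MODEL} with $a=-j(\bu)$, which is bounded on $\KK$.
\end{proof}

\begin{theorem}[Uniform length of orbits]\label{THM:LEN}
Suppose that \textup{(A1)--(A3)} hold. For every $R>0$ there is a constant $C_*$ such that, for all $L\in[0,\infty]$ and all $\bu_0\in\WW_m$ with $E(\bu_0)\le R$, the solution of \eqref{CH} satisfies
\[
\length_{\HH^1}\big(\bu;[1,\infty)\big)\le C_* .
\]
\end{theorem}

\begin{proof}
First let $L\in(0,\infty)$. With $f$ and $Z$ from Lemma~\ref{LEM:CHMODEL}, the functions $f_\eps(y,z)=f(\eps y,z)$ on the sets $Z_\eps=\{(y,z):(\eps y,z)\in Z\}$ form a tame family with parameter $\eps>0$. Here $\Delta_\eps\le C/\eps$.

For $t>\frac12$, put $y=p/\eps$ and $e=E(\bu)$, and let $z$ be the point provided by Lemma~\ref{LEM:CHMODEL} for $\bu(t)$. By \eqref{RHO}, \eqref{ID} and \eqref{MODEL}, we have at $(y,z)$
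\[
e=f_\eps,\qquad|\nabla_zf_\eps|\le Mg,\qquad\dot y=\eps j=-\partial_yf_\eps,\qquad\dot e=\partial_yf_\eps\,\dot y-g^2 .
\]
These are the relations \eqref{HYP} with $\kappa=1$. Since $\varrho\le C\big(g+|\dot y|/(1+\Delta_\eps)\big)$, Theorem~\ref{THM:MAIN} yields
\begin{equation}\label{RHOINT}
\int_{1/2}^\infty\varrho\dd t\le C .
\end{equation}
By Fubini's theorem, H\"older's inequality and \eqref{SPEED},
\[
\frac12\int_1^\infty\norm{\partial_t\bu}_{\HH^1}\dd\tau\le\int_{1/2}^\infty\int_t^{t+1}\norm{\partial_t\bu}_{\HH^1}\dd\tau\dd t\le C\int_{1/2}^\infty\varrho\dd t\le C .
\]
By Proposition~\ref{PROP:WP}(c) and the compactness of $\KK$, the solutions for $L=0$ and $L=\infty$ are limits in $\HH^1$ of such solutions at every time $t\ge1$. The length is lower semicontinuous under pointwise convergence, which completes the proof.
\end{proof}

In particular, every solution converges in $\HH^2$ as $t\to\infty$. For $L\in(0,\infty)$, estimate \eqref{RHOINT} shows that the limit lies in $\NN_m$. By translation in time, a solution with $L\in(0,\infty)$ that exists on $\R$ and has energy at most $R$ has total length at most $C_*$. It also converges to a point of $\NN_m$ as $t\to-\infty$.

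Theorem~\ref{THM:TIME} applies to \eqref{CH} as well. We record the case of a temperature that varies in time and may settle very slowly.

\begin{corollary}[Convergence under a slow quench]
Let $L\in(0,\infty)$. Replace $F(s)$ and $G(s)$ by $F(s)+\frac12\vartheta_1(t)s^2$ and $G(s)+\frac12\vartheta_2(t)s^2$, where $\vartheta_1,\vartheta_2\in C^1((1,\infty))$ are bounded and definable in an o-minimal structure containing $\Ran$. Let $\bu\in H^1_{\mathrm{loc}}((1,\infty);\HH^1)\cap L^\infty(1,\infty;\HH^3)$ be a solution with values in $\WW_m$. Then $\int_1^\infty\norm{\partial_t\bu}_*\dd t<\infty$, and $\bu(t)$ converges in $\HH^2$ to an equilibrium of the system with the constant coefficients $\vartheta_i(\infty)$.
\end{corollary}

\begin{proof}
The limits $\vartheta_i(\infty)$ exist by \ref{O:MON}. Let $Y$ be the orthogonal complement of $(\beta,1)$ in $\LL^2$, and let $X=\VV^2\cap Y$. Consider the modified energy as a function of $x=\bu-\bu_*\in X$ and of the parameter $(\vartheta_1,\vartheta_2)$. It is admissible with $\MM=\Pi_Y\bmu$, by the argument in the proof of Lemma~\ref{LEM:CHMODEL}. For fixed $L$, Poincar\'e's inequality bounds $\norm\MM$ by a multiple of $(\bmu,\bmu)_L^{1/2}=\norm{\partial_t\bu}_*$. By the chain rule, Theorem~\ref{THM:TIME} applies with $g=\norm{\partial_t\bu}_*$. Since the orbit is precompact in $\HH^2$, it converges there. The limit is an equilibrium because $\MM\to0$ along a sequence of times.
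\end{proof}

\section{Long-time dynamics for vanishing kinetic rate}\label{SEC:LIM}

\subsection{The energy branches of the LW model}

The set $\NN^\infty_m$ may be complicated, but its image in the plane of bulk mass and energy is not.

\begin{lemma}[Energy branches]\label{LEM:BRANCH}
There exist finite sets $\PP,\QQ\subset\R$ and, on each component of $\R\setminus\PP$, finitely many $C^2$ functions $c_1<\dots<c_r$, called \emph{branches}, such that the following holds for every $\bu\in\NN^\infty_m\cap\KK$ and $p=P(\bu)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $p\in\PP$, then $E(\bu)\in\QQ$.
\item If $p\notin\PP$, then $E(\bu)=c_i(p)$ and $j(\bu)=-c_i'(p)$ for one of the branches.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{LEM:CHMODEL}, the point $(p,E(\bu))$ belongs to the definable set
\[
\mathcal C=\{(p,f(p,z)):(p,z)\in Z,\ \nabla_zf(p,z)=0\}.
\]
Its vertical fibers are finite by \ref{O:SARD}. By \ref{O:CELL}, there is a finite set $\PP$ such that, over each component of $\R\setminus\PP$, the set $\mathcal C$ is a union of finitely many disjoint $C^2$ graphs.

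For such a graph $c_i$, consider those $p$ for which there is a point $(p,z)\in Z$ with $\nabla_zf=0$, $f=c_i(p)$ and $\partial_pf\ne c_i'(p)$. They cannot fill an interval. Otherwise we could select $z(p)$ by \ref{O:CHOICE} and differentiate $f(p,z(p))=c_i(p)$ to obtain a contradiction. So there are finitely many of them, and we add them to $\PP$. Finally, let $\QQ$ be the union of the fibers of $\mathcal C$ over $\PP$. Both assertions now follow from \eqref{MODEL}.
\end{proof}

\subsection{Limits of orbits and of global attractors}

\begin{definition}[Chains]
A \emph{chain} is a Lipschitz curve $\bU:[0,S]\to\WW_m$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $E\circ\bU$ is non-increasing.
\item The set $\{\sigma\in(0,S):\bU(\sigma)\notin\NN^\infty_m\}$ consists of finitely many disjoint open intervals, called \emph{fast pieces}.
\item On each fast piece, $\bU$ is an increasing reparametrization of a solution of the LW model, that is, of \eqref{WF} with $L=\infty$.
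\end{enumerate}
\end{definition}

Outside the fast pieces, we have $(E\circ\bU)'=-j(\bU)\,(P\circ\bU)'$ a.e. By (i), mass can thus be exchanged only in the direction prescribed by the sign of $\beta\theta-\mu$.

\begin{theorem}[Limits of whole orbits]\label{THM:CHAIN}
There is a number $N=N(R)$ with the following property. Let $\bu_k$ be solutions of \eqref{CH} with mass $m$, energy at most $R$ and finite $L_k\to\infty$. Let $T=[1,\infty)$, or let $T=\R$ if all $\bu_k$ exist on $\R$. Then, along a subsequence, there are a $1$-Lipschitz chain $\bU:[0,S]\to\KK$ with $S\le C_*$ and at most $N$ fast pieces, and continuous non-decreasing functions $\sigma_k$ on $T$ with $\inf\sigma_k=0$ and $\sup\sigma_k\to S$, such that
\begin{equation}\label{CONV}
\sup_{t\in T}\big\|\bu_k(t)-\bU\big(\min\{\sigma_k(t),S\}\big)\big\|_{\HH^2}\to0 .
\end{equation}
Moreover, $\bU(S)\in\NN_m$, and also $\bU(0)\in\NN_m$ if $T=\R$.
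\end{theorem}

\begin{proof}
\emph{Step 1: Compactness.}
Let $\sigma_k(t)$ be the $\HH^1$-length of $\bu_k$ on $T\cap(-\infty,t]$, and let $S_k=\sup\sigma_k$. By Theorem~\ref{THM:LEN}, $S_k\le C_*$. We can write $\bu_k=\bU_k\circ\sigma_k$ on $T$, with $1$-Lipschitz curves $\bU_k:[0,C_*]\to\KK$ that are constant on $[S_k,C_*]$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $S_k\to S$ and $\bU_k\to\bU$ uniformly in $\HH^1$, hence in $\HH^2$. This gives \eqref{CONV} and the monotonicity of $E\circ\bU$. The assertions on the end points hold for $\bU_k$, and they pass to the limit because $\NN_m\cap\KK$ is closed.

\emph{Step 2: The fast pieces.}
Let $(a,b)$ be a component of the open set $\{\sigma\in(0,S):\bU(\sigma)\notin\NN^\infty_m\}$. For large $k$, choose $t_k$ with $\sigma_k(t_k)=(a+b)/2$. Since $\bmu$ is bounded in $\HH^1$ on $\KK$, we have $\varrho\le C$ for $L\ge1$. By \eqref{SPEED}, the functions $\sigma_k(t_k+\cdot)$ are uniformly H\"older continuous on $\R$. Along a further subsequence, they converge locally uniformly to a non-decreasing function $\sigma_\infty$.

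Let $[a',b']\subset(a,b)$. By lower semicontinuity, $\norm{\nabla\bmu(\bU_k)}\ge c>0$ on $[a',b']$ for large $k$. As long as $\sigma_k\in[a',b']$, identity \eqref{ID} therefore gives
\[
c^2\le-\frac{\mathrm d}{\mathrm dt}E(\bu_k)\le C\dot\sigma_k .
\]
It follows that $\sigma_\infty$ maps the open interval $T_0=\sigma_\infty^{-1}((a,b))$ homeomorphically onto $(a,b)$, and that $E\circ\bU$ is strictly decreasing on $(a,b)$.

On $T_0$, the functions $\bu_k(t_k+\cdot)$ converge to $\bU\circ\sigma_\infty$, locally uniformly in $\HH^2$ and weakly in $H^1_{\mathrm{loc}}(T_0;\HH^1)$. Their chemical potentials are bounded in $\HH^1$ and converge weakly at each time. We may thus pass to the limit in \eqref{WF}, and $\bU\circ\sigma_\infty$ solves the LW model. In particular, $P\circ\bU$ is constant on $(a,b)$.

\emph{Step 3: The number of fast pieces.}
Write $p=P\circ\bU$ and $e=E\circ\bU$. Since $e$ is continuous and monotone, the set $\{\sigma\in(0,S):e(\sigma)\notin\QQ\}$ consists of at most $|\QQ|+1$ open intervals. Every fast piece meets one of them. We fix such an interval $I$ and count the fast pieces that meet it.

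Suppose first that $p(\sigma)\in\PP$ for some $\sigma\in I$. By Lemma~\ref{LEM:BRANCH}(a), $\sigma$ lies in a fast piece. Since $p$ is constant on this piece, the same lemma shows that it has no end point in $I$. So it contains $I$.

Otherwise, $p(I)$ lies in one component of $\R\setminus\PP$, with branches $c_1<\dots<c_r$. We claim that
\[
n(\sigma)=\#\{i:c_i(p(\sigma))<e(\sigma)\}
\]
is non-increasing on $I$. If not, there are $i$ and $\sigma'<\sigma''$ in $I$ such that $e-c_i(p)$ vanishes at $\sigma'$ and is positive on $(\sigma',\sigma'']$. Immediately after $\sigma'$, the point $(p,e)$ then lies on no branch, so these parameters belong to a fast piece. There $p$ is constant and $e$ decreases, which is a contradiction.

A fast piece whose closure lies in $I$ leads from one branch to a lower one, and thus lowers $n$. Hence at most $r+2$ fast pieces meet $I$. We can take $N=(|\QQ|+1)(r_{\max}+2)$, where $r_{\max}$ is the largest number of branches over a component.
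\end{proof}

We obtain a counterpart for $L\to\infty$ of the stability theorem \cite[Thm.~5.4]{GKY} for $L\to0$. Let $\mathcal A^{\mathrm{ch}}_m$ be the union of the images of all chains that start and end in $\NN_m$. This set is defined in terms of the energy and the LW dynamics alone.

\begin{corollary}[Upper semicontinuity at $L=\infty$]\label{COR:ATT}
The global attractors of \eqref{CH} satisfy
\[
\lim_{L\to\infty}\dist_{\HH^2}\big(\mathcal A^L_m,\mathcal A^{\mathrm{ch}}_m\big)=0 .
\]
\end{corollary}

\begin{proof}
By \cite[Lem.~4.4, Thm.~4.9]{GKY}, the set $\NN_m$ is bounded in $\HH^2$, and each point of $\mathcal A^L_m$ lies on a solution on $\R$ that approaches $\NN_m$ as $t\to-\infty$. The energy of this solution is at most $R:=\sup_{\NN_m}E$. Let $L_k\to\infty$ and $\mathbf a_k\in\mathcal A^{L_k}_m$. By Theorem~\ref{THM:CHAIN} with $T=\R$, a subsequence of $(\mathbf a_k)$ converges in $\HH^2$ to a point of $\mathcal A^{\mathrm{ch}}_m$.
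\end{proof}

\subsection{The effective equation for the mass exchange}

\begin{theorem}[Dynamics on the time scale $t\sim L$]\label{THM:SLOW}
In the situation of Theorem~\ref{THM:CHAIN} with $T=[1,\infty)$, there is a further subsequence for which
\[
\bw(s)=\lim_{k\to\infty}\bu_k(L_ks)\qquad\text{exists in $\HH^2$ for every }s>0 .
\]
The limit satisfies $\length_{\HH^1}(\bw;(0,\infty))\le C_*$. Its bulk mass $p=P(\bw)$ is Lipschitz continuous, with $p'=|\Gamma|\,j(\bw)$ a.e.

Moreover, there are times $0=s_0<s_1<\dots<s_{N'}=\infty$, with $N'$ bounded in terms of $R$, such that on each interval $(s_{i-1},s_i)$ the function $\bw$ takes its values in $\NN^\infty_m$ and one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a branch $c$ from Lemma~\ref{LEM:BRANCH} such that
\[
E(\bw)=c(p)\qquad\text{and}\qquad p'=-|\Gamma|\,c'(p).
\]
\item The functions $p$ and $E(\bw)$ are constant, and $\bw(s)\in\NN_m$ for a.e.\ $s$.
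\end{enumerate}
\end{theorem}

\begin{proof}
By Helly's theorem, a subsequence of the monotone functions $s\mapsto\sigma_k(L_ks)$ converges at every $s>0$ to a non-decreasing function $\hat\sigma$ with values in $[0,S]$. By \eqref{CONV}, the limit $\bw$ exists and equals $\bU\circ\hat\sigma$. This gives the length bound. By \eqref{ID},
\[
\frac{\mathrm d}{\mathrm ds}P\big(\bu_k(L_ks)\big)=|\Gamma|\,j\big(\bu_k(L_ks)\big),\qquad\int_{1/L_k}^\infty\big\|\nabla\bmu\big(\bu_k(L_ks)\big)\big\|^2\dd s\le\frac R{L_k}.
\]
Dominated convergence yields $p'=|\Gamma|\,j(\bw)$. Fatou's lemma shows that $\bw(s)\in\NN^\infty_m$ for a.e.\ $s$.

We cut $[0,S]$ at its end points, at the end points of the fast pieces, and at the end points of the intervals $\{E\circ\bU=q\}$, $q\in\QQ$. This produces a bounded number of points and open intervals. Their preimages under $\hat\sigma$ partition $(0,\infty)$ into intervals, whose end points we take as the $s_i$. Preimages of fast pieces have measure zero. Hence one of three cases occurs on $(s_{i-1},s_i)$.

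\emph{Case 1: $\hat\sigma$ is constant.} Then $\bw$ is constant and lies in $\NN_m^\infty$. Since $p'=0$, we have $j(\bw)=0$, and (b) holds.

\emph{Case 2: $\hat\sigma$ takes values in an interval on which $\bU\in\NN^\infty_m$ and $E\circ\bU\notin\QQ$.} By Lemma~\ref{LEM:BRANCH}(a), $P\circ\bU$ avoids $\PP$ on that interval. By continuity, $(P,E)\circ\bU$ stays on one branch $c$. Lemma~\ref{LEM:BRANCH}(b) gives $j(\bw)=-c'(p)$, and (a) holds.

\emph{Case 3: $\hat\sigma$ takes values in an interval on which $\bU\in\NN^\infty_m$ and $E\circ\bU\equiv q$.} On the set $\{p\in\PP\}$ we have $p'=0$ a.e. Near any other time, $(p,q)$ lies on a single branch $c$, so that $0=\frac{\mathrm d}{\mathrm ds}c(p)=-|\Gamma|\,c'(p)^2$. Again $p'=0$. Thus $p$ is constant and $j(\bw)=0$ a.e., and (b) holds.
\end{proof}

\begin{remark}
Theorems~\ref{THM:CHAIN} and \ref{THM:SLOW} describe all subsequential limits. We do not claim that the limit is determined by the initial datum, or that every chain is attained. The proof of Theorem~\ref{THM:MAIN} uses that the slow variable is scalar, since it applies Green's theorem in the plane. It fits \eqref{CH} because the LW model has exactly one more conservation law than the KLLM model.
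\end{remark}

\end{document}
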